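\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\T{\mathbb{T}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fii{\mathfrak{i}}
\newcommand\Bb{\mathcal{B}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Ff{\mathcal{F}}
\newcommand\Hh{\mathcal{H}}
\newcommand\bH{\mathbf{H}}
\newcommand\bR{\mathbf{R}}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\Tot{\mathrm{Tot}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\St{\mathrm{St}}
\newcommand\res{\mathrm{res}}
\newcommand{\ba}{\backslash}
\newcommand\rg{\rightarrow}
\newcommand\lgr{\longrightarrow}

\newtheorem{lem}{\textsc{Lemma}}[section]
\newtheorem{prop}[lem]{\textsc{Proposition}}
\newtheorem{cor}[lem]{\textsc{Corollary}}
\newtheorem{theo}[lem]{\textsc{Theorem}}
\numberwithin{equation}{section}

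\begin{document}

\title{On the Eisenstein functoriality in inner cohomology for arbitrary parabolic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Scholze and Clozel have shown that a Hecke eigensystem in the inner cohomology of a maximal Levi subgroup of a reductive group $G$ occurs either in the ordinary or in the compactly supported cohomology of $G$. For $\ell$--torsion coefficients we prove that every eigensystem in the cohomology of every Levi subgroup occurs in the \emph{inner} cohomology of $G$, once the level is raised at $\ell$ alone. The proof rests on a Solomon--Tits theorem for the Borel--Serre boundary in the $\ell$--adic tower. It also shows that, for $G$ almost simple, the inner classes have finite index in the cohomology of the tower.

\section{Introduction}

Let $G$ be a connected reductive group over $\Q$ and $X=G(\R)/A_GK_\infty$ its symmetric space, of dimension $d$. Here $K_\infty$ is maximal compact, and $A_G$ is the identity component of the real points of the maximal $\Q$--split central torus. For a neat compact open subgroup $K=\prod K_p$ of $G(\A_f)$ put
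$$
S_K=G(\Q)\ba (X\times G(\A_f)/K).
$$
The inner cohomology $H^\bullet_!$ is the image of $H_c^\bullet$ in $H^\bullet$.

Fix a prime $\ell$. Our coefficient ring $k$ is a finite quotient of the ring of integers of a finite extension of $\Q_\ell$, for instance a finite field or $\Z/\ell^n\Z$. Let $S\ni\ell$ be a finite set of primes outside which $K_p$ is hyperspecial, and $\Hh^S$ the unramified Hecke algebra of $G$ over $k$. If $P=MN$ is a $\Q$--parabolic subgroup, $K_M$ denotes the image of $K\cap P(\A_f)$ in $M(\A_f)$. Then $\Hh^S$ acts on the cohomology of the space $S^M_{K_M}$ attached to $M$, through the unnormalised constant term. A maximal ideal \emph{occurs} in a module if the localisation is non--zero.

Extending an argument of Scholze \cite[V.2]{Scho}, Clozel proved the following \cite[Theorems 2.4, 2.5]{Cl}: if $P$ is maximal and $\fm$ occurs in $H^i_!(S^M_{K_M},k)$, then $\fm$ occurs in $H^i(S_K,k)$ or in $H^{i+1}_c(S_K,k)$. He asked for a topological argument for the other parabolic subgroups, and pointed out two obstacles \cite[\S5]{Cl}. The direct imitation of the proof produces the zero map. Nor can the theorem be iterated, since it starts from inner classes and does not produce any.

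We show that inner classes can be produced, for all $P$, if the level is allowed to grow at $\ell$.

\begin{theo}\label{A}
Let $P=MN$ be any $\Q$--parabolic subgroup, possibly $G$ itself. If $\fm$ occurs in $H^\bullet(S^M_{K_M},k)$ or in $H_c^\bullet(S^M_{K_M},k)$, then it occurs in $H^\bullet_!(S_{K'_\ell K^\ell},k)$ for all sufficiently small $K'_\ell$.
\end{theo}

In particular $\fm$ occurs in both $H^\bullet$ and $H_c^\bullet$. The precise results are Theorems \ref{main} and \ref{finite}. They give a lower bound for the degree, allow local systems on the Borel--Serre strata, and compare the Hecke algebras up to a nilpotent ideal whose exponent depends only on $d$.

The main step is a description of the cohomology of the tower. Write $\bH^i(G)=\varinjlim_{K_\ell}H^i(S_{K_\ell K^\ell},k)$, and define $\bH^i_c(G)$, $\bH^i_!(G)$ in the same way. Theorem \ref{ST} computes $\bH^\bullet_c(G)$, up to extensions, as a sum over Bruhat cells. One consequence is:

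\begin{theo}\label{B}
If $G$ is semisimple and almost $\Q$--simple, then $\bH^i_!(G)$ has finite index in $\bH^i(G)$, for every $i$ and every $K^\ell$.
\end{theo}

Thus only finitely many boundary classes of the tower extend to the interior. Theorem \ref{triv} gives the statement for general $G$.

In arithmetic applications the boundary is usually handled by localising at an ideal that isolates one maximal stratum, as in Newton--Thorne \cite{NT} and in \cite{ACC}. The closest recent work that we know is by A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}. They remove this hypothesis for $GL(n)$ over a CM field by an induction on inner cohomology. They also prove \cite[\S5.3]{AHTW} a torsion Eisenstein functoriality for $GL(n)$, up to nilpotents and bounded $\ell$--power torsion. It keeps track of Hecke operators above $\ell$, which we do not.

Several of our tools are classical. The groups $\bH^i$ are the completed cohomology, with torsion coefficients, of Emerton and Calegari--Emerton \cite{Em,CE}. That nilmanifolds become acyclic in the tower is well known, see \cite{ACC,HJ}. The alternating sums of \S3 are those of the Solomon--Tits theorem \cite{So}. Playing two opposite unipotent radicals against each other is familiar from the congruence subgroup problem \cite{Ra}. Lemma \ref{symbol} is an argument with the modular symbols of Ash--Borel and Reeder \cite{AB,Re}.

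In \S2 we describe the boundary of the tower, and compare the faces attached to opposite parabolic subgroups. In \S3 we deduce Theorem \ref{ST} and Theorem \ref{B}. Functoriality is proved in \S4. Finally, \S5 shows which restrictions are necessary, and says what is left open.

\section{The boundary in the $\ell$--adic tower}

\subsection{} For a $\Q$--group $Q$ we write $Q_\ell=Q(\Q_\ell)$. Let $\A^\ell$ be the ring of finite ad\`eles away from $\ell$. Fix a minimal $\Q$--parabolic subgroup $P_0=M_0N_0$, with simple $\Q$--roots $\Delta$. For $J\subset\Delta$ let $P_J=M_JN_J$ be the standard parabolic subgroup and $\bar P_J=M_J\bar N_J$ its opposite. Thus $P_\emptyset=P_0$ and $P_\Delta=G$. The \emph{rank} of $P_J$ is $r(J)=|\Delta-J|$. Note that $|\Delta|\le d$.

For the sake of induction we enlarge the notion of level. A \emph{tame level} is a discrete $G(\A^\ell)$--set $Y$ with finitely many orbits and compact open stabilisers. We suppose given a commutative $k$--algebra $\Hh$ acting on $k[Y]$ by $G(\A^\ell)$--endomorphisms; by transposition it acts on functions on $Y$. The main example is
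\begin{equation}\label{ex}
Y=G(\A^\ell)/K^\ell,\qquad \Hh=\Hh^S .
\end{equation}
For $K_\ell\subset G_\ell$ compact, open and torsion--free,
$$
S(K_\ell)=G(\Q)\ba(X\times G_\ell/K_\ell\times Y)
$$
is a manifold. Let $\bH^i(G)$, $\bH^i_c(G)$, $\bH^i_!(G)$ be the direct limits over $K_\ell$ of its ordinary, compactly supported and inner cohomology with coefficients in $k$. They are smooth representations of $G_\ell$ with a commuting action of $\Hh$, and they vanish for $i>d$.

If $P=MN$ is standard, $Y_M=N(\A^\ell)\ba Y$ is a tame level for $M$, and $\Hh$ acts on $k[Y_M]$. The notation $\bH^i(M)$,\dots\ always refers to this tame level. In case (\ref{ex}), one orbit of $Y_M$ is $M(\A^\ell)/K_M^\ell$. By the Iwasawa decomposition, $\Hh^S$ preserves the corresponding summand and acts on it through the unnormalised constant term.

\subsection{} Let $Q$ be a connected linear algebraic group over $\Q$, and $E$ a finite disjoint union of spaces $Q(\A^\ell)/C$, where the subgroups $C$ are compact but not necessarily open. Denote by $\Ff(\cdot)$ the locally constant $k$--valued functions, and set
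$$
V(Q,E)=\varinjlim_U\ C^\bullet\big(Q(\Q),\Ff(Q_\ell/U\times E)\big).
$$
Here $C^\bullet$ is the standard cochain complex of the discrete group $Q(\Q)$, and $U$ runs over the compact open subgroups of $Q_\ell$. Right translation makes $V(Q,E)$ a complex of smooth $Q_\ell$--modules. It is a contravariant functor of the pair $(Q,E)$. Since $X$ is contractible, $V(G,Y)$ has cohomology $\bH^\bullet(G)$.

\begin{lem}\label{nil}
Let $N$ be the unipotent radical of $Q$, and $M=Q/N$. The inflation map $V(M,N(\A^\ell)\ba E)\rg V(Q,E)$ is a quasi--isomorphism.
\end{lem}

\begin{proof}
We may take $E=Q(\A^\ell)/C$. Shapiro's lemma expresses the cohomology through finitely many torsion--free arithmetic groups. These have finite classifying spaces, so their cohomology commutes with direct limits of coefficients. Hence $H^\bullet V(Q,E)$ is the direct limit of the cohomology of the arithmetic quotients of $Q$ of level $UC'$, where $C'\supset C$ is compact open. The same holds for $M$.

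Each such quotient is fibred, by a map $\pi$, over the corresponding quotient for $M$. The fibres are compact connected nilmanifolds $\Gamma_N\ba N(\R)$. The pro--$\ell$ completion of $\Gamma_N$ is its closure in $N_\ell$. As $\Gamma_N$ is finitely generated and nilpotent, this completion has the same cohomology as $\Gamma_N$ with coefficients in $k$. Therefore the local system $R^b\pi_*k$, $b>0$, is killed on passing to a small enough normal subgroup of $U$. The limit of the Leray spectral sequences gives the lemma.
\end{proof}

Put $V_J=V(P_J,Y)$. By the lemma,
\begin{equation}\label{HV}
H^i(V_J)=\bH^i(M_J),\quad\text{with trivial action of }N_{J,\ell}.
\end{equation}

\subsection{} By a \emph{cube} we mean a family of complexes $(C_J)_{J\subset\Delta}$ with transitive maps $C_J\rg C_I$ for $I\subset J$. For $A\subset\Delta$, let $\Tot_AC$ be the total complex of the $C_J$, $J\subset A$, with $C_J$ placed in degree $|A-J|$ and the usual signs. Then $(\Tot_AC)[-r(A)]$ is a subcomplex of $\Tot_\Delta C$.

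Restriction makes $V=(V_J)$ a cube, and $V_J\rg V_I$ commutes with $P_{I,\ell}$ and $\Hh$. Composition with these maps gives a second cube $(\Ind_{P_{J,\ell}}^{G_\ell}V_J)$, where induction is smooth and unnormalised. Set
$$
\Cc=\Tot_\Delta\big(\Ind_{P_{J,\ell}}^{G_\ell}V_J\big).
$$

\begin{lem}\label{BSlem}
$H^\bullet(\Cc)=\bH^\bullet_c(G)$, compatibly with $G_\ell$ and $\Hh$. The projection $\Cc\rg V_\Delta$ induces the natural map $\bH^\bullet_c(G)\rg\bH^\bullet(G)$.
\end{lem}

\begin{proof}
In the Borel--Serre compactification of $S(K_\ell)$, the closure of the stratum of type $J$ is
$$
\bar S_J=P_J(\Q)\ba\big(\overline{e(P_J)}\times G_\ell/K_\ell\times Y\big).
$$
The closed face $\overline{e(P_J)}$ is contractible, and $\bar S_I\cap\bar S_J=\bar S_{I\cap J}$ \cite{BS}. By Mayer--Vietoris, the total complex of the singular cochains of the $\bar S_J$ computes $H^\bullet_c(S(K_\ell),k)$.

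The tensor product of the singular chains of $\overline{e(P_J)}$ with the bar resolution of $P_J(\Q)$ maps to each of its factors. This gives quasi--isomorphisms, natural in $J$ and in the coefficients, relating the cochains of $\bar S_J$ to $C^\bullet(P_J(\Q),\Ff(G_\ell/K_\ell\times Y))$. The last complex is the space of $K_\ell$--invariants in $\Ind\, V_J$. Now pass to the limit.
\end{proof}

We will express $\bH^\bullet_c(G)$ through the groups
$$
\bR^i(M_A)=H^i(\Tot_AV),
$$
in which no induction at $\ell$ appears. By Lemma \ref{nil}, inflation is a quasi--isomorphism $V(P_J\cap M_A,Y_{M_A})\rg V_J$ for all $J\subset A$. So $\bR^i(M_A)$ depends only on $M_A$ and its tame level. It maps naturally to $\bH^i(M_A)$.

\subsection{} We now compare $P_J$ with $\bar P_J$ through their common Levi subgroup. To do this at an arbitrary tame level we use the Bruhat--Tits buildings $\Bb_p$ of $G(\Q_p)$, $p\ne\ell$.

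Let $\Bb_p(M_J)\subset\Bb_p$ be the union of the apartments of the maximal $\Q_p$--split tori of $M_J$. Recall that an apartment is a strict fundamental domain for the unipotent radical of any minimal parabolic subgroup containing its torus \cite{BrT}. Any two points of $\Bb_p(M_J)$ lie in one of its apartments. It follows that $\Bb_p(M_J)$ is a strict fundamental domain for $N_J(\Q_p)$.

Let $\Bb$ be the restricted product of the $\Bb_p$ with respect to the hyperspecial points given by an integral model; almost all of these lie in $\Bb_p(M_0)$. Every compact open subgroup of $G(\A^\ell)$ fixes a point of $\Bb$. So there is an equivariant map $x:Y\rg\Bb$. Fix one, and put
$$
\Omega_J=\{y\in Y:\ x(y)_p\in\Bb_p(M_J)\text{ for all }p\ne\ell\}.
$$
This set is stable under $M_J(\A^\ell)$, and $\Omega_I\subset\Omega_J$ for $I\subset J$.

\begin{lem}\label{omega}
The map $\Omega_J\rg Y_{M_J}$ is surjective, with finite fibres of order prime to $\ell$. For $I\subset J$, each fibre of $\Omega_I\rg Y_{M_I}$ is a union of fibres of $\Omega_J\rg Y_{M_J}$.
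\end{lem}

\begin{proof}
The fundamental domain property gives the surjectivity. It also shows that the fibre through $y$ is the orbit of $y$ under the stabiliser of $x(y)$ in $N_J(\A^\ell)$. This stabiliser is a compact group, a product of pro--$p$ groups with $p\neq\ell$. The last assertion follows because $N_J\subset N_I$ and $x$ is constant on each fibre.
\end{proof}

In particular $\Omega_J$ is a tame level for $M_J$. Let
$$
E_J=\bar P_J(\A^\ell)\times^{M_J(\A^\ell)}\Omega_J ,\qquad V'_J=V(M_J,\Omega_J),\qquad V''_J=V(\bar P_J,E_J).
$$
The inclusions of groups and of sets give maps $E_I\rg E_J$ and $\Omega_J\rg E_J$. Thus $V'$ and $V''$ are cubes, and restriction gives maps of cubes
$$
V\xrightarrow{\ a\ }V'\xleftarrow{\ b\ }V''.
$$
In position $J$ they commute with $M_{J,\ell}$. We do not let $\Hh$ act on $V'$ or $V''$; they will serve only to prove that certain maps are injective.

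\begin{prop}\label{opp}
$(i)$ Each $b:V''_J\rg V'_J$ is a quasi--isomorphism.

$(ii)$ For every $A$, the map $a:\Tot_AV\rg\Tot_AV'$ is injective in cohomology.
\end{prop}

\begin{proof}
Since $\bar N_J(\A^\ell)\ba E_J=\Omega_J$, the map $b$ is a left inverse of the inflation of Lemma \ref{nil}. This proves $(i)$.

By Lemma \ref{omega} we can average over the fibres of $\Omega_J\rg Y_{M_J}$. We get a surjection $V'_J\rg V^0_J:=V(M_J,Y_{M_J})$. Its kernel consists of the cochains whose sum on every fibre is zero. By the last part of that lemma these kernels form a subcube, so $V^0$ is a quotient cube of $V'$. The composite $V_J\rg V'_J\rg V^0_J$ is again a left inverse of inflation. Hence $\Tot_AV\rg\Tot_AV^0$ is a quasi--isomorphism, and $(ii)$ follows.
\end{proof}

\section{Cohomology with compact support: the Bruhat filtration}

\subsection{} We first study the restriction of $\Cc$ to a finite subset $Z$ of the flag variety $P_{0,\ell}\ba G_\ell$. Let $Z_J$ be the image of $Z$ in $P_{J,\ell}\ba G_\ell$. Let $\Cc(Z)$ be the total complex of the cube whose $J$--th term consists of the $P_{J,\ell}$--equivariant maps $P_{J,\ell}Z\rg V_J$. There is a restriction map $\Cc\rg\Cc(Z)$.

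Suppose that $z\in Z$ is alone in its fibre of $Z\rg Z_A$. The maps supported on $P_{J,\ell}z$, for $J\subset A$, then form a subcomplex. Evaluation at a representative of $z$ identifies it with $(\Tot_AV)[-r(A)]$. We obtain
$$
\iota_z:(\Tot_AV)[-r(A)]\lgr\Cc(Z).
$$

\begin{lem}\label{key}
Assume moreover that there is $\zeta\in\Z[Z]$, with coefficient $1$ at $z$, whose image in $\Z[Z_{\{\alpha\}}]$ is zero for every $\alpha\notin A$. Then $\iota_z$ is injective in cohomology.
\end{lem}

\begin{proof}
The big cell $P_0\bar N_0$ is Zariski open and $G_\ell$ is Zariski dense. After a right translation we may therefore represent $Z$ by a subset of $\bar N_{0,\ell}$. As $P_J\cap\bar P_J=M_J$, the set $Z_J$ is then also the set of $M_{J,\ell}$--cosets in $M_{J,\ell}Z\subset\bar P_{J,\ell}$.

Let $\Cc'(Z)$ be the total complex of the $M_{J,\ell}$--equivariant maps $M_{J,\ell}Z\rg V'_J$, and let
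$$
\Cc''(Z)=\Tot_\Delta\big(V''_J\otimes\Ff(Z_J)\big).
$$
Restriction followed by $a$ maps $\Cc(Z)$ to $\Cc'(Z)$. Define $\Phi:\Cc''(Z)\rg\Cc'(Z)$ by
$$
\Phi(v\otimes h)(g)=h(g)\,b(gv)\qquad(g\in M_{J,\ell}Z).
$$
This makes sense because $\bar P_{J,\ell}$ acts on $V''_J$. It is a map of cubes because $V''_J\rg V''_I$ commutes with $\bar P_{I,\ell}$. On the summand indexed by the coset of $g$, it is the automorphism $g$ followed by $b$. By Proposition \ref{opp}$(i)$, $\Phi$ is a quasi--isomorphism.

Define $\iota'_z$, $\iota''_z$ as we defined $\iota_z$. Omitting the shifts, we have a commutative diagram
$$
\begin{matrix}
\Tot_AV&\xrightarrow{\ a\ }&\Tot_AV'&\xleftarrow{\ b\circ z\ }&\Tot_AV''\\
\noalign{\vskip1mm}
\downarrow\iota_z&&\downarrow\iota'_z&&\downarrow\iota''_z\\
\noalign{\vskip1mm}
\Cc(Z)&\lgr&\Cc'(Z)&\xleftarrow{\ \ \Phi\ \ }&\Cc''(Z).
\end{matrix}
$$
The two arrows pointing left are quasi--isomorphisms, and $a$ is injective in cohomology. So it suffices to give $\iota''_z$ a left inverse.

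The formula $v\otimes h\mapsto\langle h,\zeta\rangle v$ defines a map of cubes $V''_J\otimes\Ff(Z_J)\rg V''_J$. By hypothesis it vanishes unless $J\subset A$. It thus maps $\Cc''(Z)$ into the subcomplex $(\Tot_AV'')[-r(A)]$. It is a left inverse of $\iota_z''$, since $\zeta$ has coefficient $1$ at $z$.
\end{proof}

\subsection{} Let $B\subset P_0$ be a minimal $\Q_\ell$--parabolic subgroup. Let $W$ be the Weyl group of a maximal $\Q_\ell$--split torus of $B\cap M_0$, with length $|w|$ and representatives $\dot w\in G_\ell$. Let $W_J$ be the parabolic subgroup of $W$ attached to $P_J$, and $W^0$ the set of $w$ that are minimal in $W_\emptyset w$. For $w\in W^0$ put
$$
A(w)=\{\alpha\in\Delta:\ w\text{ is minimal in }W_{\{\alpha\}}w\}.
$$
The simple reflections of $W_J$ are those of $W_\emptyset$ and of the $W_{\{\alpha\}}$, $\alpha\in J$. Hence $w$ is minimal in $W_Jw$ if and only if $J\subset A(w)$.

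Let $U_w\subset B_\ell$ be the product of the root groups of the positive roots that $w$ makes negative. For $J\subset A(w)$, the map $u\mapsto P_{J,\ell}\dot wu$ is a homeomorphism from $U_w$ onto a Bruhat cell of $P_{J,\ell}\ba G_\ell$. Put $G(n)=\bigcup_{|w|\le n}B_\ell\dot wB_\ell$, where $w$ runs over $W$. The set $P_{J,\ell}G(n)$ is closed \cite{BT1}; it is the union of the cells with $w\in W^0$, $J\subset A(w)$ and $|w|\le n$.

Let $F^n\subset\Cc$ be the subcomplex whose $J$--th term consists of the functions vanishing on $P_{J,\ell}G(n-1)$. This is a finite filtration, stable under $\Hh$, with $F^0=\Cc$. Evaluation at the points $\dot wu$ gives
\begin{equation}\label{gr}
F^n/F^{n+1}=\bigoplus_{w\in W^0,\ |w|=n}C_c^\infty(U_w,k)\otimes(\Tot_{A(w)}V)[-r(A(w))].
\end{equation}
Indeed, if $J\not\subset A(w)$ the point $\dot wu$ lies in $P_{J,\ell}G(n-1)$, so there are no transition maps between different $w$.

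\begin{theo}\label{ST}
The spectral sequence of this filtration degenerates at $E_1$. Thus $\bH^i_c(G)$ has a finite filtration by $\Hh$--submodules with
$$
\mathrm{gr}\ \bH^i_c(G)\cong\bigoplus_{w\in W^0}C_c^\infty(U_w,k)\otimes\bR^{\,i-r(A(w))}(M_{A(w)}).
$$
\end{theo}

\begin{proof}
It is enough to show that $H^\bullet(F^n/F^{n+1})\rg H^\bullet(\Cc/F^{n+1})$ is injective for every $n$, for then all the connecting maps vanish. The module $C_c^\infty(U_w,k)$ is flat. So a class $\xi$ in the source is a family of functions $\xi_w$ on $U_w$ with values in $\bR^\bullet(M_{A(w)})$. Suppose $\xi_w(u)\neq0$, and put $A=A(w)$.

Let $W'$ be generated by the simple reflections $s$ with $|sw|<|w|$. Then $w$ is the longest element of $W'w$. Set
$$
z_v=P_{0,\ell}\,\dot v\dot wu\quad(v\in W'),\qquad Z=\{z_v\},\qquad\zeta=\sum_{v\in W'}(-1)^{|v|}[z_v].
$$
For $v\ne1$ the point $z_v$ lies in $P_{0,\ell}G(n-1)$, while $z=z_1$ does not lie in $P_{A,\ell}G(n-1)$. So $z$ is alone in its fibre of $Z\rg Z_A$, and has coefficient $1$ in $\zeta$. If $\alpha\notin A$, one of the generators $s$ of $W'$ lies in $W_{\{\alpha\}}$. The terms $v$ and $sv$ of $\zeta$ then cancel in $\Z[Z_{\{\alpha\}}]$.

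The restriction $\Cc\rg\Cc(Z)$ factors through $\Cc/F^{n+1}$. It sends $\xi$ to $\iota_z(\xi_w(u))$, which is non--zero by Lemma \ref{key}.
\end{proof}

\begin{cor}\label{crit}
Let $P=MN$ be standard, of rank $r$.

$(i)$ The image of $\bR^i(M)\rg\bH^i(M)$ is exactly $\bH^i_!(M)$.

$(ii)$ The $\Hh$--module $C_c^\infty(\bar N_\ell,k)\otimes\bH^i_!(M)$ is a subquotient of $\bH^{i+r}_c(G)$.
\end{cor}

\begin{proof}
For $(i)$ we may assume $M=G$. The map $\Cc\rg V_\Delta$ factors through $\Cc/F^1=\Tot_\Delta V$, and $\bH^i_c(G)\rg\bR^i(G)$ is surjective by the theorem. For $(ii)$, let $P=P_J$ and take $w$ minimal in the coset under $W_J$ of the longest element of $W$. Then $A(w)=J$ and $U_w$ is conjugate to $\bar N_\ell$.
\end{proof}

Part $(i)$ says that a class of the tower vanishes on the whole boundary as soon as it vanishes on the faces lying over a single $\ell$--adic flag.

\subsection{} Let $G_1,\dots,G_m$ be the isotropic almost $\Q$--simple normal subgroups of $G$. They correspond to the connected components $\Delta_1,\dots,\Delta_m$ of $\Delta$. Let $G_j^+\subset G_{j,\ell}$ be the subgroup generated by the unipotent elements, and $\fii_j\subset k[G_j^+]$ the augmentation ideal.

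All the $\Q_\ell$--simple factors of $G_j$ are isotropic. We use two facts about such a factor: the subgroup generated by its unipotent elements is open \cite{BT2}, and every proper normal subgroup of that subgroup is central \cite{Ti}. In particular $G_j^+$ is open in $G_{j,\ell}$.

\begin{theo}\label{triv}
For all $i$, we have $\fii_1\cdots\fii_m\,\bH^i(G)\subset\bH^i_!(G)$.
\end{theo}

\begin{proof}
Put $R_j=\bigcap_{\alpha\in\Delta_j}N_{\Delta-\{\alpha\}}$. This unipotent subgroup of $G_j$ contains the root group of the highest $\Q$--root. Up to isogeny $G_j$ is the restriction of scalars of an absolutely almost simple group, and $R_j$ that of a non--trivial unipotent subgroup. So $R_{j,\ell}$ meets each $\Q_\ell$--simple factor non--trivially, and its normal closure in $G_j^+$ is $G_j^+$.

Let $T_j$ be the quotient of $\Tot_\Delta V$ formed by the $V_J$ with $J\supset\Delta_{j+1}\cup\dots\cup\Delta_m$. Thus $T_0=V_\Delta$ and $T_m=\Tot_\Delta V$, and $P_{0,\ell}$ acts on every $T_j$. The kernel $D_j$ of $T_j\rg T_{j-1}$ involves only sets $J\not\supset\Delta_j$, for which $R_j\subset N_J$. Filter $D_j$ by $|J|$. By (\ref{HV}), each $u\in R_{j,\ell}$ satisfies $(u-1)^{|\Delta|}=0$ on $H^\bullet(D_j)$. Since $\ell$ is nilpotent in $k$, there is an $n$, independent of $u$, such that $u^{\ell^n}$ acts trivially. But every element of $R_{j,\ell}$ is an $\ell^n$--th power. Hence $R_{j,\ell}$ acts trivially on $H^\bullet(D_j)$.

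By the long exact sequence, $u-1$ maps $H^i(T_{j-1})$ into the image of $H^i(T_j)$. Applying this for $j=1,\dots,m$ and using Corollary \ref{crit}$(i)$, we find that
$$
(u_1-1)\cdots(u_m-1)\qquad(u_j\in R_{j,\ell})
$$
kills $\bH^i(G)/\bH^i_!(G)$. The annihilator of this module is a two--sided ideal of $k[G_\ell]$. The groups $G_j^+$ commute with each other, and the $u_j-1$ generate $\fii_j$ as a two--sided ideal. The theorem follows.
\end{proof}

We can now prove Theorem \ref{B}. If $G$ is anisotropic, all classes are inner. Otherwise $m=1$, and the open subgroup $G_1^+$ of $G_\ell$ acts trivially on $\bH^i(G)/\bH^i_!(G)$. The Pontryagin dual of $\bH^i(G)$ is finitely generated over the Noetherian ring $k[[K_\ell]]$ \cite{Em,CE}. The dual of our quotient is a submodule on which an open subgroup acts trivially, so it is finite. \qed

\section{Functoriality in inner cohomology}

\subsection{} Let $\T$ be the completion of $\Hh$ with respect to its ideals of finite index. All the cohomology groups below, and all the terms of the spectral sequences, are unions of finite $\Hh$--modules. They are therefore $\T$--modules, and $\Hh$--linear maps between them are $\T$--linear. A maximal ideal $\fm$ of finite index defines an idempotent $e_\fm\in\T$. It occurs in one of these modules exactly when $e_\fm$ does not kill it.

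Let $U\subset G_\ell$ be a compact, torsion--free pro--$\ell$ subgroup of dimension $e$, not necessarily open. Put $\bH^\bullet(G;U)=\varinjlim_{K_\ell\supset U}H^\bullet(S(K_\ell),k)$. We have the Hochschild--Serre spectral sequence
\begin{equation}\label{HS}
E_2^{s,t}=H^s(U,\bH^t(G))\Longrightarrow\bH^{s+t}(G;U),
\end{equation}
compatible with $\T$ and with the cup product by $H^\bullet(U,k)$.

In what follows $U$ is open in a semisimple or unipotent group, so its adjoint action has determinant $1$. By Lazard's duality theorem \cite{La}, the cohomology of $U$ vanishes above degree $e$, and $H^e(U,L)$ is naturally the module of coinvariants $L_U$, for any smooth $k[U]$--module $L$. Let $\omega\in H^e(U,k)$ correspond to $1$. For $y\in L^U$, the class $\omega\cup y$ is then the image of $y$ in $L_U$.

\begin{prop}\label{top}
Let $\fa\subset\T$ be an ideal that kills $\bH^n(G)$ for all $n>i$. Then $\fa^{d^2}\bH^i(G)\subset\bH^i_!(G)$.
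\end{prop}

\begin{proof}
Since $m\le d$, Theorem \ref{triv} reduces us to proving $\fa^d\bH^i(G)\subset\fii_j\bH^i(G)$ for each $j$. Let $y\in\bH^i(G)$, and let $\bar G_j$ be the adjoint group of $G_j$, viewed as a quotient of $G$. The class $y$ comes from some small level $K_\ell=U\times U'$. Here $U$ is open in $G_j^+$, of dimension $e=\dim G_j$, and embeds in $\bar G_{j,\ell}$, while $U'$ maps trivially to $\bar G_{j,\ell}$.

The image of $\omega$ in $H^e(S(K_\ell),k)$ is zero. Indeed, on a component with fundamental group $\Gamma$ it is the pull--back of $\omega$ by $\Gamma\rg K_\ell\rg U$. This map factors through the image of $\Gamma$ in $\bar G_j$. That image is a torsion--free arithmetic group, acting freely and properly on a symmetric space of dimension $<e$.

In (\ref{HS}), $y\in E_2^{0,i}$ is a permanent cycle. Hence $\omega\cup y\in E_2^{e,i}$ becomes zero in $E_\infty$. The kernel of $E_2^{e,i}\rg E_\infty^{e,i}$ is built from the images of at most $d$ differentials, all issued from rows $t>i$. It is therefore killed by $\fa^d$. Thus $\fa^dy$ vanishes in $\bH^i(G)_U$, and so lies in $\fii_j\bH^i(G)$.
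\end{proof}

\subsection{} In this paragraph $P=P_J=MN$ is maximal and $e=\dim N$. Choose a decreasing basis $K(n)$, $n\ge0$, of torsion--free open pro--$\ell$ subgroups of $G_\ell$. We take them normal in $K(0)$, with Iwahori decompositions $K(n)=\bar N(n)M(n)N(n)$. Put $U=N(0)$ and $K_\ell=K(n)U$, so that $K_\ell\subset\bar N_\ell P_\ell$. The space
$$
S^P=P(\Q)\ba\big(e(P)\times P_\ell/M(n)U\times Y\big)
$$
is open in the Borel--Serre boundary of $S(K_\ell)$. Let $S^M$ be the space attached to $M$ with levels $M(n)$ and $Y_M$. Let $\pi:S^P\rg S^M$ be the fibration by nilmanifolds, and $\pi_*$ the integration along its fibres.

\begin{lem}\label{symbol}
The composite
$$
H^{i+e}(S(K_\ell),k)\xrightarrow{\ \res\ }H^{i+e}(S^P,k)\xrightarrow{\ \pi_*\ }H^i(S^M,R^e\pi_*k)
$$
is surjective.
\end{lem}

\begin{proof}
Let $\varepsilon$ be the character by which $G(\Q)$ acts on the orientations of $X$. The ring $k$ is self--injective. By Poincar\'e duality we must therefore show that
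$$
H^\bullet_c(S^M,k(\varepsilon))\xrightarrow{\ \pi^*\ }H^\bullet_c(S^P,k(\varepsilon))\xrightarrow{\ \delta\ }H^{\bullet+1}_c(S(K_\ell),k(\varepsilon))
$$
is injective, $\delta$ being the connecting map.

Put $L=\Ff(G_\ell/K_\ell\times Y)\otimes\varepsilon$ and $L^0=\Ff(M_\ell/M(n)\times Y_M)\otimes\varepsilon$. We identify $L^0$ with the $N(\A_f)$--invariant functions in $L$ supported on $P_\ell K_\ell\times Y$. Restriction to $M_\ell\times\Omega_J$, followed by averaging as in \S2.4, is an $M(\Q)$--equivariant retraction $\mathrm{pr}:L\rg L^0$.

Let $\St_G\subset\Z[G(\Q)/P_0(\Q)]$ be the Steinberg module. By the Solomon--Tits theorem it is the only homology of the complex formed by the $\Z[G(\Q)/P_I(\Q)]$, $I\subset\Delta$. The proof of Lemma \ref{BSlem} and Shapiro's lemma then identify the source and the target of $\delta\pi^*$ with
$$
\Ext^\bullet_{M(\Q)}(\St_M,L^0)\quad\text{and}\quad\Ext^\bullet_{G(\Q)}(\St_G,L).
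$$
Up to sign, $\delta\pi^*$ is obtained in two steps. One first inflates to
$$
\Ext^\bullet_{P(\Q)}(\St_M,L)=\Ext^\bullet_{G(\Q)}\Big(\bigoplus_{P'}\St_{P'},L\Big),
$$
where $P'$ runs over the rational conjugates of $P$ and $\St_{P'}$ is the Steinberg module of its Levi quotient. One then restricts along $\St_G\subset\bigoplus\St_{P'}$.

Let $T$ be the maximal split central torus of $M$. The parabolic subgroups containing $T$ form a subcomplex of the Tits building. It is the suspension of the building of $M$, with poles $P$ and $\bar P$. This gives an $M(\Q)$--map $\sigma:\St_M\rg\St_G$ (cf.\ \cite{Re}). Its component at $P$ is the identity, and its component at $P'$ vanishes unless $T\subset P'$.

We claim that restriction to $M(\Q)$, composed with $\sigma$ and $\mathrm{pr}$, is a left inverse of $\delta\pi^*$. By Mackey's formula the composite is a sum over the $M(\Q)$--orbits of the groups $P'=\gamma P\gamma^{-1}$ containing $T$. The term $P'=P$ is the identity. The term for $P'$ factors through $\mathrm{pr}:\gamma L^0\rg L^0$. Comparing supports, this map is zero unless $\gamma\in M_\ell K_\ell P_\ell\subset\bar N_\ell P_\ell$. But $P$ is the only $T$--fixed point of the big cell $\bar NP/P$. So all the other terms vanish.
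\end{proof}

\begin{prop}\label{step}
Let $\fa\subset\T$ be an ideal that kills $\bH^n(G)$ for all $n>i$. Then $\fa^{d^2+d}$ kills $\bH^i(M)$.
\end{prop}

\begin{proof}
Pass to the limit over the groups $K_\ell=K(n)U$. Lemma \ref{symbol} gives a surjection
$$
\pi_*\circ\res:\bH^{i+e}(G;U)\lgr H':=\varinjlim H^i(S^M,R^e\pi_*k).
$$
It is $\T$--linear, since $\pi_*$ is an edge map of the spectral sequence for $N(\Q)\subset P(\Q)$, and this is natural in the coefficients. For large $n$ the class $\omega$ defines a class on $S^P$. As in the proof of Lemma \ref{nil}, it restricts to a generator of the top cohomology of each fibre. By the projection formula,
$$
\theta:\bH^i(M)\lgr H',\qquad\theta(y)=\pi_*(\omega\cup\pi^*y),
$$
is an isomorphism of $\T$--modules.

Restriction maps (\ref{HS}) to the analogous spectral sequence
$$
H^s(U,\bH^t(M))\Longrightarrow\varinjlim H^{s+t}(S^P,k),
$$
where $U$ acts trivially on $\bH^t(M)$. Here the edge map from the last column is $y\mapsto\omega\cup\pi^*y$. So if $\eta:\bH^i(G)_U\rg\bH^{i+e}(G;U)$ denotes the edge map of (\ref{HS}), we have $\pi_*\circ\res\circ\eta=\theta\circ\res$.

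The cokernel of $\eta$ is built from at most $d$ terms lying in rows $t>i$, and is killed by $\fa^d$. By the surjectivity of $\pi_*\circ\res$,
$$
\fa^d\,\bH^i(M)\subset\res\big(\bH^i(G)\big).
$$
Inner classes restrict to zero, so Proposition \ref{top} concludes the proof.
\end{proof}

\subsection{} We arrive at the main result.

\begin{theo}\label{main}
There is an integer $c$, depending only on $d$, with the following property. Let $P=MN$ be a standard parabolic subgroup of rank $r\ge0$. If an ideal $\fa\subset\T$ kills $\bH^n_!(G)$ for all $n\ge i+r$, then $\fa^c$ kills $\bH^i(M)$ and $\bH^i_c(M)$.

In particular, a maximal ideal occurring in $\bH^i(M)$ or in $\bH^i_c(M)$ occurs in $\bH^n_!(G)$ for some $n\ge i+r$.
\end{theo}

\begin{proof}
Let $n\ge i+r$, and suppose that $\fa^s$ kills $\bH^{n'}(G)$ for all $n'>n$. By Proposition \ref{top}, $\fa^{sd^2+1}$ kills $\bH^n(G)$. By descending induction from $n=d$, a bounded power of $\fa$ kills $\bH^n(G)$ for all $n\geq i+r$.

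Choose a chain $G\supset M^1\supset\dots\supset M^r=M$ of standard Levi subgroups, each maximal in the preceding one. Apply Proposition \ref{step} to each of these groups in turn, with its tame level. We find that a bounded power of $\fa$ kills $\bH^n(M^j)$ for all $n\ge i+r-j$. For $j=r$ this is the assertion on $\bH^i(M)$.

By Lemma \ref{BSlem} for $M$, the module $\bH^i_c(M)$ has a filtration of length at most $d+1$. Its $s$--th graded piece is a subquotient of a sum of representations induced from $\bH^{i-s}(M')$, with $M'\subset M$ of rank $r+s$ in $G$. The case just proved applies to these. For the last assertion take $\fa=e_\fm\T$.
\end{proof}

We now return to finite level, in the situation (\ref{ex}). Let $K=K_\ell K^\ell$ be neat, and let $S_K^{BS}(P)$ be the Borel--Serre stratum of type $P$. By a local system on $S_K^{BS}(P)$, or on $S^M_{K_M}$, we mean one defined by a smooth representation of $K_\ell$, or of $K_{M,\ell}$, on a finite free $k$--module $L$.

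\begin{theo}\label{finite}
Let $\fa$ be the annihilator of $\bH^\bullet_!(G)$ in $\T$. For every $P=MN$, the ideal $\fa^{c(d+1)}$ kills the cohomology of $S^M_{K_M}$ and of $S_K^{BS}(P)$, with or without compact support, with coefficients in any local system.
\end{theo}

\begin{proof}
The local system becomes constant in the tower. For $S^M_{K_M}$, the limit of the cohomology is a direct summand of $\bH^\bullet(M)\otimes L$ or of $\bH_c^\bullet(M)\otimes L$. For the stratum it is $\Ind\,\bH^\bullet(M)\otimes L$ or $\Ind\,\bH_c^\bullet(M)\otimes L$; the argument of Lemma \ref{nil} applies with compact supports, the fibres being compact. Theorem \ref{main} shows that $\fa^c$ kills these modules. The Hochschild--Serre spectral sequence back to finite level has at most $d+1$ rows.
\end{proof}

Theorem \ref{A} follows, on choosing $P_0\subset P$. Indeed $e_\fm\notin\fa$, so there is a non--zero class in $\bH^\bullet_!(G)_\fm$. It comes from an inner class at some finite level, all of whose pull--backs are inner and non--zero. \qed

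\begin{cor}\label{last}
Let $\fm$ occur in one of the groups of Theorem \ref{finite}.

$(i)$ The highest degree $q$ in which $\fm$ occurs is the same for $\bH^\bullet(G)$, $\bH^\bullet_c(G)$ and $\bH^\bullet_!(G)$. Moreover $\bH^q(G)_\fm=\bH^q_!(G)_\fm$.

$(ii)$ If $K_\ell$ is a pro--$\ell$ group, $\fm$ occurs in both $H^\bullet(S_K,k)$ and $H^\bullet_c(S_K,k)$, at the level $K$ itself.
\end{cor}

\begin{proof}
Part $(i)$ follows from Theorem \ref{main} for $P=G$ and from Proposition \ref{top}, with $\fa=e_\fm\T$. For $(ii)$, let $t$ be the lowest degree with $\bH^t(G)_\fm\ne0$. By Hochschild--Serre, $H^t(S_K,k)_\fm=\bH^t(G)_\fm^{K_\ell}$, and this is non--zero since $K_\ell$ is pro--$\ell$. The same argument applies with compact supports.
\end{proof}

\textbf{Remark}.--- The exponent in Theorem \ref{finite} does not depend on $k$ or $K_\ell$. Consider the $\ell$--adic Hecke algebra of tame level $K^\ell$, the projective limit of the Hecke algebras of the $H^\bullet(S_K,\Z/\ell^n\Z)$. Its surjection onto the analogous algebra for the inner cohomology therefore has nilpotent kernel.

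\section{Limits of the method}

\subsection{} The group $SL(2)$ shows that several restrictions are necessary.

With complex coefficients its inner cohomology is cuspidal, and contains no Eisenstein eigensystem at any level. So Theorem \ref{A} is a phenomenon of torsion coefficients.

The level must be allowed to grow. The modular curve of full level $3$ has genus $0$, hence no inner cohomology at all. For $\ell=3$ this also shows that Corollary \ref{last}$(ii)$ does not extend to $H^\bullet_!$.

The constants in $\bH^0$ are not inner, so the finite quotient in Theorem \ref{B} need not vanish. Finally $\bH^n=0$ for $n\ge2$, so the bound $n\geq i+r$ of Theorem \ref{main} is attained, with $i=0$ and $r=1$.

\subsection{} Three questions are not settled here. We do not determine the degree $q$ of Corollary \ref{last}; this problem belongs with the conjectures of Calegari and Emerton \cite{CE}. We do not know whether the nilpotent ideal in Theorem \ref{finite} can be removed.

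Lastly, Clozel's theorem for maximal $P$ holds at every neat level, and in this respect it is not contained in ours. When $K_\ell$ is not pro--$\ell$, for instance hyperspecial, we do not know whether an eigensystem of a non--maximal Levi subgroup must occur in $H^\bullet(S_K,k)$ or $H^\bullet_c(S_K,k)$ without any change of level.

\end{document}
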